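\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\p}{\partial}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Lop}{\mathcal L}
\newcommand{\dd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Static black holes in equilibrium]{Static black holes held in equilibrium by multiple scalar spikes}
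\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\ge2$ we construct asymptotically flat static solutions of the four-dimensional Einstein--Maxwell--Klein--Gordon equations that contain $n$ black holes. All horizons are nondegenerate, and there are no struts or other singularities on or outside them. The scalar potential can be chosen nonnegative, so that the dominant energy condition holds. For suitable potentials that take negative values, the same construction gives $n$ uncharged black holes. Each black hole lies at the center of a spike of the scalar field. The spikes alternate in sign, and their exponentially weak repulsion balances gravity when the gravitational coupling is small.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A self-interacting charged scalar field in general relativity is described by a Lorentzian metric $g$ on a four-manifold, a one-form $\mathcal A$ with field strength $\mathcal F=d\mathcal A$, and a complex function $\Phi$. They satisfy the Einstein--Maxwell--Klein--Gordon system
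\begin{subequations}\label{EMKG}
\begin{align}
\Ric_{\mu\nu}&=2\mathcal F_{\mu\alpha}\mathcal F_\nu{}^\alpha-\tfrac12\mathcal F_{\alpha\beta}\mathcal F^{\alpha\beta}g_{\mu\nu}
+\kappa\bigl(\re(D_\mu\Phi\,\overline{D_\nu\Phi})+P(|\Phi|)g_{\mu\nu}\bigr),\\
\nabla_\mu\mathcal F^{\mu\nu}&=-\tfrac12\kappa q\,\im(\overline\Phi D^\nu\Phi),\\
D^\mu D_\mu\Phi&=P'(|\Phi|)\,\Phi/|\Phi| .
\end{align}
\end{subequations}
Here $D=\nabla-\I q\mathcal A$, the constant $q>0$ is the charge of the field, $\kappa>0$ is its gravitational coupling, and $P$ is its potential. The null energy condition holds for every $P$. The dominant energy condition holds if $P\ge0$.

We study solutions of the form
\[
g=-V^2dt^2+\hat g,\qquad \mathcal A=\Psi\,dt,\qquad \Phi=u\qquad\text{on }\R\times\operatorname{int}\Sigma ,
\]
where $V,\Psi,u$ are real functions on a Riemannian three-manifold $(\Sigma,\hat g)$ with boundary. We call such a solution a \emph{regular static $n$-black-hole solution} if it has the following properties.
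\begin{enumerate}[label=\rm(\roman*)]
\item $\Sigma$ is diffeomorphic to $\R^3$ with $n$ open balls removed, and $\hat g,V,\Psi,u$ are smooth up to the boundary.
\item $V>0$ in the interior and $V=0$ on $\p\Sigma$. On the $j$-th boundary sphere, $|\nabla V|_{\hat g}$ equals a constant $\mathfrak g_j>0$, the surface gravity. The fields $g,\mathcal A,\Phi$ extend smoothly across a bifurcate Killing horizon attached to each sphere.
\item In the end of $\Sigma$, the quantities $\hat g_{ik}-\delta_{ik}$, $V-1$ and $\Psi-\Psi(\infty)$ are $O(|x|^{-1})$, their derivatives of order $k$ are $O(|x|^{-1-k})$, and $u$ decays exponentially.
\end{enumerate}

Whether several black holes can remain at rest is an old question. The vacuum metrics of Bach and Weyl \cite{BW} and of Israel and Khan \cite{IK} describe collinear black holes, but they have conical singularities, or struts, between the horizons. Bunting and Masood-ul-Alam \cite{BM} proved that no regular static vacuum solution has more than one nondegenerate horizon, and the same holds in electrovacuum \cite{Mas}. The only static electrovacuum equilibria of several black holes are the Majumdar--Papapetrou solutions, whose horizons are all degenerate \cite{HH,CT}. For material bodies, Beig and Schoen \cite{BS} ruled out static configurations separated by a totally geodesic surface, while Andersson and Schmidt \cite{AS} constructed static systems of elastic bodies without horizons.

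It is therefore natural to ask whether a matter field obeying the usual energy conditions can hold \emph{nondegenerate} black holes in static equilibrium in an asymptotically flat spacetime. Numerical work points to scalar fields. Two or more boson stars of alternating sign can be in equilibrium \cite{YE,HKPRS}. Herdeiro and Radu \cite{HR1} computed a pair of equal static black holes, one in each lump of an odd scalar soliton, for a potential that violates the weak energy condition. They also computed a spinning, nonstatic pair \cite{HR2}. A single static charged black hole with scalar hair and a nonnegative potential was found numerically in \cite{HSY,HR0}. Rigorous constructions for such fields include spherical boson stars \cite{BiW} and one rotating hairy black hole \cite{CSR}. To the best of our knowledge, no existence theorem with two or more nondegenerate horizons was available for \eqref{EMKG}, with or without the Maxwell field.

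Our starting point is a recent construction in fluid mechanics. Extending the single-spike solution of \cite{EWZ}, Fan, Wang and Zheng \cite{FWZ} built stationary water waves from a vertical chain of ground states with alternating signs. Neighbors in the chain repel each other, the two boundaries of the fluid push the chain together, and the spacings solve a nondegenerate nearest-neighbor system. We use the same kind of chain. Here the long-range attraction of gravity takes the place of the boundaries, and each spike traps a black hole in its potential well.

The hypotheses concern the potential and a number $\omega\ge0$, which is the frequency of $\Phi$ in the gauge where $\mathcal A$ vanishes at infinity. Put
\[
G(t)=P(t)-\tfrac12\omega^2t^2,\qquad \gamma=G'.
\]
\begin{enumerate}[label=\rm(\Alph*)]
\item\label{A} $P\in C^\infty(\R)$ is even, $P(0)=0$ and $\gamma'(0)=1$. The equation $\Delta U=\gamma(U)$ has a positive radial solution $U$ on $\R^3$ that tends to zero at infinity.
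\item\label{B} The kernel of $\Delta-\gamma'(U)$ in $H^2(\R^3)$ is spanned by the three partial derivatives of $U$.
\item\label{C} $q>\omega$, and
\[
3\omega(q-\omega)\int_{\R^3}U^2<\int_{\R^3}|\nabla U|^2,\qquad
\omega^2(q^2-\omega^2)U(0)^2<-2(q^2+\omega^2)\,G(U(0)).
\]
\end{enumerate}
One always has $G(U(0))<0$, by Lemma \ref{lem:U}. Thus \ref{C} holds for all $q>0$ if $\omega=0$, and for all $q>\omega$ close to $\omega$ otherwise. We set $\eps=\omega/q\in[0,1)$ and
\begin{equation}\label{densities}
\varsigma=\frac{2G(U)}{1-\eps^2}+\frac{q^2U^2}{2},\qquad
\varrho=-G(U)-\eps^2\varsigma,\qquad
M=\frac1{4\pi}\int_{\R^3}\varrho,\qquad N=\frac1{4\pi}\int_{\R^3}\varsigma .
\end{equation}
We also write $\Lambda=\lim_{r\to\infty}r\e^rU(r)>0$.

\begin{theorem}\label{main}
Assume \ref{A}, \ref{B} and \ref{C}. Let $n\ge2$ and $\mu_1,\dots,\mu_n>0$. There is $\kappa_0>0$ such that, for every $\kappa\in(0,\kappa_0)$, the system \eqref{EMKG} has an axisymmetric regular static $n$-black-hole solution with $\Psi(\infty)=\eps$. If $\omega=0$, then $\mathcal A\equiv0$.

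As $\kappa\to0$, the area and the surface gravity of the $j$-th horizon satisfy
\begin{equation}\label{area}
\operatorname{Area}_j=\frac{16\pi\kappa^2\mu_j^2}{(1-\eps^2)^2}(1+o(1)),\qquad
\mathfrak g_j=\frac{(1-\eps^2)^2}{4\kappa\mu_j}(1+o(1)).
\end{equation}
In the coordinates \eqref{metric}, the horizons are segments of the axis with centers $z_1<\dots<z_n$, and
\begin{gather}
u(x)=\sum_{j=1}^n(-1)^{j+1}U(x-z_j\vec e_3)+o(1)\quad\text{uniformly in }x,\label{uexp}\\
z_{j+1}-z_j=\log\frac1\kappa+\log\log\frac1\kappa+\log\frac{\Lambda^2}{2T_j^*}+o(1),\label{spacing}
\end{gather}
where
\begin{equation}\label{Tstar}
T_j^*=\sum_{i\le j<l}\frac{(M+\mu_i)(M+\mu_l)-\eps^2N^2}{(l-i)^2}>0,\qquad j=1,\dots,n-1 .
\end{equation}
\end{theorem}

For $0<\beta<3/16$, the equation $\Delta U=U-U^3+\beta U^5$ has a positive radial decaying solution on $\R^3$, and this solution satisfies \ref{B}. After a rescaling, this is proved in \cite{KOPV}; see also \cite{LRN}. Taking $\beta=1/8$, with $\omega=1$ and with $\omega=0$, gives two explicit cases.

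\begin{corollary}\label{cor}
Let $n\ge2$.
\begin{enumerate}[label=\rm(\alph*)]
\item Let $P(t)=t^2-t^4/4+t^6/48$, which is positive for $t\ne0$, and fix $q>1$ sufficiently close to $1$. For all small $\kappa>0$, the system \eqref{EMKG} has a regular static $n$-black-hole solution. It satisfies the dominant energy condition.
\item Let $P(t)=t^2/2-t^4/4+t^6/48$. For all small $\kappa>0$, the Einstein equations coupled to one real scalar field with potential $P$, and no Maxwell field, have a regular static $n$-black-hole solution.
\end{enumerate}
\end{corollary}

Part (a) shows that the dominant energy condition does not force a static nondegenerate horizon to be connected. Part (b) proves the existence of equilibria of the type computed in \cite{HR1}, for any number of black holes and any limiting ratios of their sizes.

Formula \eqref{Tstar} has a mechanical meaning. Up to a common factor, $T_j^*$ is the total Newton and Coulomb force between the first $j$ bodies and the others. It is carried by the overlap of the $j$-th and $(j+1)$-th spikes, which does the work of a strut. The masses of the black holes and of the spikes are both of order $\kappa$, so the black holes are not test bodies. The result is perturbative: $\kappa_0$ depends on $n$, $\mu_j$, $P$ and $q$. We make no claim about stability, or about the field equations inside the horizons.

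\subsection*{Outline of the construction}
In conformal coordinates on the orbit space, \eqref{EMKG} becomes a semilinear elliptic system together with one complex constraint. The approximate solution is an Israel--Khan metric, charged by a change of variables, together with an alternating chain of ground states. We solve for the correction modulo finitely many multipliers in spaces based on $W^{2,5/2}$. The exponent is below $3$, so the singular coefficients at the poles of the horizons are admissible. It is above $2$, which is needed to control the axis.

We then choose the $2n-1$ relative positions of spikes and horizons so as to remove the scalar multipliers and the struts. Liouville's theorem gives the constraint, and a bootstrap in adapted charts gives smoothness. Writing the axisymmetric Einstein equations with Laplacians in several dimensions is a known device; see \cite{BGSM,AKR,CSR}.

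\medskip
\noindent\textbf{Notation.} We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $\kappa$. We write $a\preceq b$, or $a=O^*(b)$, if $|a|\le C|\log\kappa|^Cb$. Functions of $(\rho,z)$, $\rho\ge0$, are identified with axisymmetric functions of $x\in\R^3$, and a number $z$ with the point $z\vec e_3$. Integrals and norms are over $\R^3$ unless stated otherwise, and $\langle x\rangle=(1+|x|^2)^{1/2}$. The symbol $\Div$ is the flat divergence in the $(\rho,z)$-plane, and
\[
\Delta_d=\p_\rho^2+\frac{d-2}{\rho}\p_\rho+\p_z^2,\qquad \Delta=\Delta_3,\qquad \zeta=z+\I\rho,\qquad \p=\tfrac12(\p_z-\I\p_\rho).
\]
Thus $\Delta_d$ is the Laplacian of $\R^{d-1}\times\R$ acting on functions that are radial in the first factor.

\section{Reformulation of the field equations}

\subsection{Conformal parametrization of the orbit space}
We look for a metric
\begin{equation}\label{metric}
g=-V^2dt^2+V^{-2}\bigl(\e^{2K}(d\rho^2+dz^2)+W^2d\theta^2\bigr),\qquad\theta\in\R/2\pi\mathbb Z,
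\end{equation}
with all unknowns depending on $(\rho,z)$. This is a doubly warped product over $g_2=V^{-2}\e^{2K}|d\zeta|^2$, with warping functions $V$ and $X=W/V$. The nonzero parts of its Ricci tensor are
\[
\Ric^t_t=-\frac{\Div_{g_2}(W\nabla\log V)}{W},\quad
\Ric^\theta_\theta=-\frac{\Div_{g_2}(W\nabla\log X)}{W},\quad
\Ric(g_2)-\frac{\nabla^2_{g_2}V}{V}-\frac{\nabla^2_{g_2}X}{X}.
\]
Put $\Pi=V^{-2}\bigl(P(u)-\tfrac12q^2u^2\Psi^2V^{-2}\bigr)$ and
\[
\mathcal E=\frac{|\nabla V|^2-|\nabla\Psi|^2}{V^2}+\frac\kappa2|\nabla u|^2+\kappa\e^{2K}\Pi .
\]
The $tt$ Einstein equation, the Maxwell equation and the scalar equation are the Euler--Lagrange equations of $\int W\mathcal E\,d\rho\,dz$ with respect to $V,\Psi,u$. Given these, the $\theta\theta$ equation and the trace of the equations on the base are equivalent to
\[
\Delta_2W=-2\kappa W\e^{2K}\Pi,\qquad \Delta_2K=-\mathcal E .
\]
The trace-free part on the base is the constraint $\Q=0$, where
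\[
\Q=\p^2W-2\p K\,\p W+2W\,\frac{(\p V)^2-(\p\Psi)^2}{V^2}+\kappa W(\p u)^2 .
\]
All other components of \eqref{EMKG} hold identically.

We replace $(V,\Psi)$ by $(v,h)$ through
\begin{equation}\label{harrison}
V=\frac{(1-\eps^2)\e^v}{1-w},\qquad \Psi=h\e^vV,\qquad w=h^2\e^{2v}<1 .
\end{equation}
This is a form of Harrison's charging transformation \cite{Har}. Direct differentiation gives
\[
V^{-2}(dV^2-d\Psi^2)=dv^2-\e^{2v}dh^2 .
\]
Moreover $\e^{2K}\Pi=EH(w,u)$, where
\[
E=\e^{2K-2v},\qquad H(w,u)=\Bigl(\frac{1-w}{1-\eps^2}\Bigr)^2\Bigl(P(u)-\frac{q^2wu^2}{2}\Bigr).
\]
With $J=\e^{2v}|\nabla h|^2$, the equations become
\begin{subequations}\label{red}
\begin{align}
\Delta_2W&=-2\kappa WEH,\label{redW}\\
\Div(W\nabla v)&=-WJ+\kappa WE(wH_w-H),\label{redv}\\
\Div(W\e^{2v}\nabla h)&=-\kappa WE\e^{2v}hH_w,\label{redh}\\
\Div(W\nabla u)&=WEH_u,\label{redu}\\
\Delta_2K&=-\mathcal E=-|\nabla v|^2+J-\tfrac\kappa2|\nabla u|^2-\kappa EH,\label{redK}
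\end{align}
\end{subequations}
and
\begin{equation}\label{Q}
\Q=\p^2W-2\p K\,\p W+2W\bigl((\p v)^2-\e^{2v}(\p h)^2\bigr)+\kappa W(\p u)^2 .
\end{equation}
At infinity we shall have $v=0$, $h=\eps$ and $w=\eps^2$. By \eqref{densities},
\begin{equation}\label{Hvalues}
H(\eps^2,\cdot)=G,\qquad H_w(\eps^2,U)=-\varsigma,\qquad (wH_w-H)(\eps^2,U)=\varrho .
\end{equation}

The next lemma is the contracted Bianchi identity in these variables.

\begin{lemma}\label{lem:bianchi}
If \eqref{redW}--\eqref{redu} hold in an open set, then $2\bar\p\Q=-(\Delta_2K+\mathcal E)\,\p W$ there.
\end{lemma}

\begin{proof}
For any functions $m$ and $f$ we have $4\bar\p(m(\p f)^2)=2\p f\,\Div(m\nabla f)-|\nabla f|^2\p m$. Apply this with $(m,f)=(W,v)$, $(W\e^{2v},h)$ and $(W,u)$, and use \eqref{redv}--\eqref{redu}. The terms $\pm4WJ\,\p v$ cancel, so the last two terms of \eqref{Q} contribute
\[
2\kappa WE\bigl(\p H-2H\p v\bigr)-2(\mathcal E-\kappa EH)\,\p W
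\]
to $4\bar\p\Q$. Here $\p H$ is the derivative of the composite function $H(w,u)$. By \eqref{redW}, the first two terms contribute
\[
-2\kappa EH\,\p W-2\kappa WE\bigl(\p H-2H\p v\bigr)-2\Delta_2K\,\p W .
\]
Adding these expressions proves the lemma.
\end{proof}

\subsection{Approximate solution}
Let $L$ be the large root of
\begin{equation}\label{L}
\Lambda^2L\e^{-L}=2\kappa .
\end{equation}
The parameters $(T,\delta)$ range over a fixed compact subset of $(0,\infty)^{n-1}\times\R^n$, and all estimates are uniform on this set. The centers $\tau_j$ of the spikes and $z_j$ of the horizons are
\begin{equation}\label{param}
\tau_1=0,\qquad \tau_{j+1}-\tau_j=L-\log T_j,\qquad z_j=\tau_j+\delta_jL^{-2}.
\end{equation}
We put
\[
\sigma_j=(-1)^{j+1},\qquad U_j=U(\cdot-\tau_j),\qquad U_*=\sum_j\sigma_jU_j,\qquad Z_j=\sigma_j\p_zU_j .
\]

Let $m_j=\kappa\mu_j$ and $z_j^\pm=z_j\pm m_j$. The segment $[z_j^-,z_j^+]$ of the axis is the $j$-th \emph{rod}. Let $r_j^\pm=|x-z_j^\pm|$, and let $\dd$ be the distance to the set of all endpoints. Define
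\begin{equation}\label{lambda}
\lambda_j=-\frac12\int_{z_j^-}^{z_j^+}\frac{dz'}{|x-z'|}=\frac12\log\frac{r_j^++r_j^--2m_j}{r_j^++r_j^-+2m_j},\qquad \lambda=\sum_j\lambda_j .
\end{equation}
For an endpoint $e$, put $r_e=|x-e|$. Put $\iota_e=1$ if $e$ is a lower endpoint and $\iota_e=-1$ otherwise. Define
\begin{equation}\label{k}
k=-\frac14\sum_{e,e'}\iota_e\iota_{e'}\log Y_{ee'},\qquad Y_{ee'}=r_er_{e'}+(z-e)(z-e')+\rho^2 .
\end{equation}
These are the potentials of the Israel--Khan metric \cite{IK}. They vanish at infinity, and for $\rho>0$ they satisfy
\begin{equation}\label{weyl}
\Delta\lambda=0,\qquad \p k=2\I\rho(\p\lambda)^2,\qquad \Delta_2k=-|\nabla\lambda|^2 .
\end{equation}
Our ansatz is
\begin{equation}\label{ansatz}
W=\rho\e^s,\qquad v=\lambda+a,\qquad h=\eps(1+b),\qquad K=k+c,\qquad u=U_*+\phi,
\end{equation}
with $s,a,b,c,\phi$ small. Then $E=E_0\e^{2(c-a)}$, where $E_0=\e^{2k-2\lambda}$. Since $\lambda\le0$, the condition $w<1$ holds whenever $a$ and $b$ are uniformly small.

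\subsection{Basic properties of $U$ and of the background}
Let $A$ and $B$ be the decaying solutions of $\Delta A=\varrho$ and $\Delta B=\varsigma$. Let
\[
S(r)=-\frac12\int_r^\infty t\,\bigl(\tfrac12U'(t)^2-G(U(t))\bigr)\,dt .
\]
For $f=A,B,S,\varrho,\varsigma$ we write $f_j=f(\cdot-\tau_j)$ and $f_*=\sum_jf_j$, without signs.

\begin{lemma}\label{lem:U}
Under \ref{A}, both $U$ and $-U'$ equal $\Lambda r^{-1}\e^{-r}(1+o(1))$ at infinity, and $G(U(0))<0$. The function $S$ is smooth and radial, it and its derivatives are $O(\e^{-r})$, and
\begin{equation}\label{S}
\Delta_4S=-2G(U),\qquad \Delta_2S=-\tfrac12|\nabla U|^2-G(U).
\end{equation}
Also $r^2A'\to M$ and $r^2B'\to N$ at infinity, and $A''(0)=\varrho(0)/3$. Under \ref{C},
\begin{equation}\label{signs}
\varrho(0)>0,\qquad M>\eps|N| .
\end{equation}
\end{lemma}

\begin{proof}
By comparison, $U$ decays exponentially. Its asymptotics then follow from the equation $(rU)''=(1+O(U^2))rU$. The function $\mathfrak e=\frac12U'^2-G(U)$ satisfies $\mathfrak e'=-2U'^2/r$ and tends to zero, so $-G(U(0))=\mathfrak e(0)>0$. Since $S'=r\mathfrak e/2$ and $S''=\mathfrak e/2-U'^2$, we get \eqref{S}. The statements on $A$ and $B$ follow by radial integration.

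We have $\varrho=-\frac{1+\eps^2}{1-\eps^2}G(U)-\frac12\omega^2U^2$, so $\varrho(0)>0$ is the second inequality in \ref{C}. Put $I_1=\frac1{24\pi}\int|\nabla U|^2$ and $I_2=\frac1{8\pi}\int U^2$. The Pohozaev identity gives $\int G(U)=-4\pi I_1$. Hence
\[
M-\eps N=\frac{1+\eps}{1-\eps}\bigl(I_1-\omega(q-\omega)I_2\bigr),\qquad
M+\eps N=\frac{1-\eps}{1+\eps}\bigl(I_1+\omega(q+\omega)I_2\bigr).
\]
Both numbers are positive by \ref{C}.
\end{proof}

By \eqref{L}, for $j\ne l$ the product $U_jU_l$ is $O^*(\kappa)$ in every polynomially weighted Lebesgue norm. The same holds for products of derivatives. We use this without further comment.

Near an endpoint $z_j^\pm$ we use the conformal chart
\begin{equation}\label{chart}
\rho=2y_1y_2,\qquad z-z_j^\pm=\pm(y_1^2-y_2^2),\qquad y_1,y_2\ge0 .
\end{equation}
In this chart $|d\zeta|^2=4|y|^2|dy|^2$, and the rod is $\{y_1=0\}$. We call a function \emph{regular} if it is smooth for $\rho>0$, smooth and even in $y_1$ and $y_2$ near each endpoint, and smooth and even in $\rho$ near all other points of the axis. We write $f\sim f'$ if $f/f'$ is regular and positive near the point under consideration. Finally, put
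\[
\chi=2\I\rho\,\p\lambda=\rho\lambda_\rho+\I\rho\lambda_z,\qquad
\bar\lambda=-\sum_j\frac{m_j}2\Bigl(\frac1{r_j^+}+\frac1{r_j^-}\Bigr),\qquad
\varpi=\sum_j\frac{\kappa}{\kappa+|x-z_j|},
\]
and write $[f]_j=f(z_j^+)-f(z_j^-)$ and $\lambda^{(j)}=\lambda-\lambda_j$.

\begin{lemma}\label{lem:bg}
The background has the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item We have $|\chi|+\dd|\lambda_z|\lesssim\varpi$. On the axis, $\chi=1$ inside the rods and $\chi=0$ outside. For axisymmetric $f$,
\begin{equation}\label{drift}
|\nabla\lambda\cdot\nabla f|\lesssim\varpi\bigl(|\nabla^2f|+\dd^{-1}|\nabla f|\bigr).
\end{equation}
\item At axis points outside the rods, $\e^{2\lambda}\sim1$ and $E_0\sim1$. Inside a rod, $\e^{2\lambda}\sim\rho^2$ and $E_0\sim1$. At an endpoint, $\e^{2\lambda}\sim y_1^2$ and $E_0\sim|y|^{-2}$.
\item We have
\begin{align}
|\e^{2\lambda}-1|+|E_0-1|+|\bar\lambda|&\lesssim\kappa(1+\dd^{-1}),\label{bg1}\\
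|\e^{2\lambda}-1-2\bar\lambda|+|E_0-1+2\bar\lambda|&\lesssim\kappa^2(1+\dd^{-2}).\label{bg2}
\end{align}
\item The function $k$ is constant on each component of the axis minus the rods. Its value just above the $j$-th rod minus its value just below is $2[\lambda^{(j)}]_j$. Inside the $j$-th rod, $\lim_{\rho\to0}\e^{2\lambda-k}/\rho$ is a constant equal to $(1+O(\kappa))/(4m_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Differentiating \eqref{lambda} gives
\[
\chi_j:=2\I\rho\,\p\lambda_j=\frac12\Bigl(\frac{\bar\zeta-z_j^-}{r_j^-}-\frac{\bar\zeta-z_j^+}{r_j^+}\Bigr),\qquad
\p_z\lambda_j=\frac12\Bigl(\frac1{r_j^+}-\frac1{r_j^-}\Bigr).
\]
The bounds follow because $|r_j^+-r_j^-|\le2m_j$ and $\max_\pm r_j^\pm$ is comparable to $\kappa+|x-z_j|$. For \eqref{drift}, write $\nabla\lambda\cdot\nabla f=(\re\chi)f_\rho/\rho+\lambda_zf_z$ and note that $f_\rho/\rho$ is an eigenvalue of the Hessian $\nabla^2f$ in $\R^3$.

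(b) Put $\nu_e^\pm=r_e\pm(z-e)$. Then
\[
\nu_e^+\nu_e^-=\rho^2,\qquad \e^{2\lambda}=\prod_e(\nu_e^-)^{\iota_e},\qquad
Y_{ee'}=\tfrac12(\nu_e^+\nu_{e'}^++\nu_e^-\nu_{e'}^-)+\rho^2 .
\]
Fix a point of the axis. If $e$ lies below it, then $\nu_e^+\sim1$ and $\nu_e^-\sim\rho^2$. If $e$ lies above it, the roles are exchanged. So $Y_{ee'}\sim1$ for endpoints on the same side, and $Y_{ee'}\sim\rho^2$ for endpoints on opposite sides. If the point is itself an upper endpoint $e_0$, then $\nu_{e_0}^+=2y_1^2$, $\nu_{e_0}^-=2y_2^2$ and $Y_{e_0e_0}=2|y|^4$. In that case $Y_{e_0e}\sim y_1^2$ for $e<e_0$, and $Y_{e_0e}\sim y_2^2$ for $e>e_0$.

The sums of $\iota_e$ below and above the point are $(0,0)$ outside the rods, $(1,-1)$ inside a rod, and $(1,0)$ at an upper endpoint. Multiplying the factors gives (b). Lower endpoints are handled by reflection.

(c) Let $k_j$ be the function \eqref{k} for the $j$-th rod alone, and let $k^\times=k-\sum_jk_j$. By (b), $k^\times$ is regular. By \eqref{weyl},
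\begin{equation}\label{cross}
\p k^\times=2\sum_{j<l}\chi_j\,\p\lambda_l,\qquad \chi_j\,\p\lambda_l=\chi_l\,\p\lambda_j .
\end{equation}
In each term, let the derivative fall on the potential of the more distant rod. This gives $|\nabla k^\times|\lesssim\kappa^2(\kappa+\rho)^{-1}(L+\rho)^{-2}$. Integrating from $\rho=\infty$ yields $|k^\times|\lesssim\kappa^2$. For one rod,
\[
\e^{2\lambda_j}=1-\frac{4m_j}{r_j^++r_j^-+2m_j},\qquad
\e^{2k_j-2\lambda_j}=1+\frac{m_j}{r_j^+}+\frac{m_j}{r_j^-}+\frac{(r_j^+-r_j^-)^2+4m_j^2}{4r_j^+r_j^-}.
\]
These formulas give \eqref{bg1} and \eqref{bg2} for one rod. At most one rod is within distance $1$ of any point, so the general case follows by taking products.

(d) On the axis, $k_j=0$ outside the $j$-th rod, and $\e^{2\lambda_j-k_j}/\rho\to1/(4m_j)$ inside it. By \eqref{cross}, $\p_zk^\times$ equals $0$ outside the rods and $2\p_z\lambda^{(j)}$ inside the $j$-th rod. This proves (d).
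\end{proof}

\section{Linear theory}

\subsection{The gluing system}
Fix $\eta\in C_c^\infty(\{\rho>0\})$ with $\int\eta\,d\rho\,dz=1$, and let
\[
\Lop=\Delta+2\nabla\lambda\cdot\nabla .
\]
We insert \eqref{ansatz} into \eqref{red} and add real multipliers $\beta,\alpha_1,\dots,\alpha_n$. This leads to the system
\begin{subequations}\label{sys}
\begin{align}
\Delta_4s&=-|\nabla s|^2-2\kappa EH,\label{syss}\\
\Lop b&=-\nabla(s+2a)\cdot\nabla b-\kappa E(1+b)H_w,\label{sysb}\\
\Delta a&=-\nabla\lambda\cdot\nabla s-\nabla s\cdot\nabla a-J+\kappa E(wH_w-H),\label{sysa}\\
\Delta_2c+\beta\eta&=-2\nabla\lambda\cdot\nabla a-|\nabla a|^2+J-\tfrac\kappa2|\nabla u|^2-\kappa EH,\label{sysc}\\
\Delta\phi-\gamma'(U_*)\phi-\sum_j\alpha_jZ_j&=EH_u-\sum_j\sigma_j\gamma(U_j)-\gamma'(U_*)\phi-\nabla s\cdot\nabla u .\label{sysphi}
\end{align}
\end{subequations}
A solution with $\beta=\alpha_1=\dots=\alpha_n=0$ solves \eqref{red}. If $\eps=0$, then $h\equiv0$ and $b$ does not enter the other equations.

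From now on $p=5/2$. Let $\Omega_1=\{|x|<2\}$, and let $\Omega_R=\{\frac12<|x|<2\}$ for $R=2,4,8,\dots$. We use the spaces of axisymmetric functions with norms
\[
\|f\|_\X=\sup_RR^{3/4}\|f(R\,\cdot)\|_{W^{2,p}(\Omega_R)},\quad
\|F\|_\Y=\sup_RR^{11/4}\|F(R\,\cdot)\|_{L^p(\Omega_R)},\quad
\|\phi\|_\Z=\|\langle x\rangle\phi\|_{W^{2,p}} .
\]
By Sobolev embedding, the norm of $\X$ controls $f$ in $C^{4/5}(\R^3)$ and $\nabla f$ in $L^5\cap L^{15}$. The norm of $\Z$ controls $\langle x\rangle\phi$ in $L^\infty$ and $\langle x\rangle\nabla\phi$ in $L^5\cap L^{15}$. Also $\|F\|_\Y\lesssim\|\langle x\rangle^2F\|_{L^p}$. Since $p<3$, Hardy's inequality applies at each endpoint. Together with \eqref{drift}, these facts give
\begin{equation}\label{products}
\|\nabla f\cdot\nabla f'\|_\Y\lesssim\|f\|_\X\|f'\|_\X,\qquad
\|\dd^{-1}\nabla f\|_\Y+\|\nabla\lambda\cdot\nabla f\|_\Y\lesssim\|f\|_\X .
\end{equation}
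On any unit ball, $\varpi(1+\dd^{-1})$ has $L^p$ norm $O(\kappa^{3/p-1})=O(\kappa^{1/5})$. The functions $f=A_*,B_*,S_*$ satisfy $|\nabla^if|\preceq\langle x\rangle^{-1-i}$ for $i\le2$. Therefore
\begin{equation}\label{smalldrift}
\|\nabla\lambda\cdot\nabla f\|_\Y\preceq\kappa^{1/5}\qquad\text{for }f=A_*,B_*,S_* .
\end{equation}

\subsection{Linear theory for the scalar field}

\begin{lemma}\label{lem:scalar}
Let $\kappa$ be small. For every axisymmetric $F$ with $\langle x\rangle F\in L^p$, there are unique $\phi\in\Z$ and $\alpha\in\R^n$ such that
\[
\Delta\phi-\gamma'(U_*)\phi-\sum_j\alpha_jZ_j=F,\qquad\int\phi Z_j=0\quad(1\le j\le n).
\]
Moreover $\|\phi\|_\Z\preceq\|\langle x\rangle F\|_{L^p}$.
\end{lemma}

\begin{proof}
We first show that $\|\phi\|_{W^{2,p}}+|\alpha|\lesssim\|F\|_{L^p}$. Testing with $Z_j$ gives $|\alpha|\lesssim\|F\|_{L^p}+o(1)\|\phi\|_{L^p}$. If the estimate fails, there is thus a sequence with $\kappa\to0$, $\|\phi\|_{W^{2,p}}=1$, $F\to0$ and $\alpha\to0$.

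Any weak limit of $\phi(\cdot+\tau_j)$ is an axisymmetric $W^{2,p}$ solution of $\Delta\psi=\gamma'(U)\psi$ that is orthogonal to $\p_zU$. It decays exponentially, so it vanishes by \ref{B}. Hence $(\gamma'(U_*)-1)\phi\to0$ in $L^p$. It follows that $(\Delta-1)\phi\to0$ in $L^p$, which contradicts the normalization.

The problem is Fredholm of index zero, so it is uniquely solvable. The inverse of $\Delta-1$ respects the weight $\langle x\rangle$, and $\langle x\rangle|\gamma'(U_*)-1|+\|\langle x\rangle Z_j\|_{L^p}\lesssim L$. This gives the weighted estimate.
\end{proof}

\subsection{Linear theory for the gravitational and electric fields}
Let $\Gamma_d$ be the fundamental solution of the Laplacian on $\R^d$. We use the weighted Calder\'on--Zygmund theorem \cite{CF}: if $\mathfrak w$ is a Muckenhoupt $A_p$ weight, then the map $F\mapsto\nabla^2(\Gamma_d*F)$ and the maximal operator are bounded on $L^p(\mathfrak w)$. Splitting $f$ into a potential and a harmonic function gives, for bounded open sets $O\Subset O'$,
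\begin{equation}\label{CZ}
\|f\|_{W^{2,p}(O,\mathfrak w)}\lesssim\|\Delta_{\R^d}f\|_{L^p(O',\mathfrak w)}+\|f\|_{L^\infty(O')} .
\end{equation}
The same estimate holds for $\Delta_{\R^d}+\nabla\psi\cdot\nabla$ with $\psi$ smooth, as one sees by considering $\e^{\psi/2}f$. We need the weights
\begin{equation}\label{weights}
|y'|^{3-d}\ \text{ on }\R^{d-1}\times\R\quad(2\le d\le5),\qquad |y|^{-3}|y'|^{-2}\ \text{ on }\R^4\times\R^2,
\end{equation}
where $y'$ is the component in the first factor. For $d=2$ the weight is in $A_p$ because $p>2$. The others are in $A_1$. For the last weight, this is checked separately on balls far from the origin, where $|y|$ is comparable to a constant, and on balls centered at the origin, where it follows from homogeneity and local integrability.

\begin{lemma}\label{lem:flat}
Let $F\in\Y$, and regard it as a function on $\R^{d-1}\times\R$. For $d=3,4$, the potential $f=\Gamma_d*F$ satisfies $\Delta_df=F$ and $\|f\|_\X\lesssim\|F\|_\Y$. For $d=2$, the same bound holds for $f=\Gamma_2*(F-\beta\eta)$, where $\beta=\int_{\rho>0}F\,d\rho\,dz$ and all functions are extended evenly in $\rho$.
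\end{lemma}

\begin{proof}
By approximation we may take $F$ smooth with compact support in $\{\rho>0\}$. Normalize $\|F\|_\Y=1$. On bounded sets, the $L^p(\R^3)$ norm of an axisymmetric function controls its norm in $L^p(\R^4)$. By H\"older's inequality it also controls its norm in $L^{6/5}(\R^2)$. In each dimension the exponent exceeds $d/2$. In particular $|\beta|\lesssim1$.

Let $d=3,4$. The part of $F$ on the dyadic region of size $R$ contributes $O(\langle x\rangle^{2-d}R^{d-11/4})$ to $f(x)$ if $R\le\langle x\rangle$, and $O(R^{-3/4})$ otherwise. Let $d=2$. The source has mean zero, so we may use the kernel $\frac1{2\pi}\log(|x-x'|/\langle x\rangle)$. The two bounds then become $\langle x\rangle^{-1}R^{1/4}$ and $R^{-3/4}(1+\log(R/\langle x\rangle))$. In all cases, summation gives $|f|\lesssim\langle x\rangle^{-3/4}$.

Now apply \eqref{CZ} to $f(R\,\cdot)$ with the weight $\rho^{3-d}$. This weight turns the measure of $\R^d$ into a multiple of that of $\R^3$, so we obtain the required bounds on all derivatives in $\rho$ and $z$ up to order two. The remaining Hessian entry $f_\rho/\rho$ is controlled by Hardy's inequality
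\[
\int_0^r|f_\rho/\rho|^p\rho\,d\rho\lesssim\int_0^r|f_{\rho\rho}|^p\rho\,d\rho ,
\]
which holds because $f_\rho=0$ on the axis and $p>2$.
\end{proof}

The drift in $\Lop$ is not a small perturbation near the rods, so this operator needs a separate argument.

\begin{lemma}\label{lem:electric}
For small $\kappa$, the operator $\Lop:\X\to\Y$ is invertible, and its inverse is bounded uniformly in $\kappa$.
\end{lemma}

\begin{proof}
We have $\Lop=\rho^{-1}\e^{-2\lambda}\Div(\rho\e^{2\lambda}\nabla\,\cdot)$. By Lemma \ref{lem:bg}(b), this is a Laplacian with a smooth gradient drift on $\R^3$ away from the rods, and on $\R^4\times\R$ near an interior point of a rod. Near an endpoint $\rho\e^{2\lambda}\sim y_1^3y_2$, so $4|y|^2\Lop$ is such an operator on $\R^4\times\R^2$. In each of these spaces the set $\{\rho=0\}$ has codimension at least two. It is therefore removable for bounded solutions and for $H^1$ solutions. In particular, a solution $f\in\X$ of $\Lop f=0$ is regular, and it vanishes by the maximum principle.

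\emph{Step 1: smooth data.} Let $F$ be smooth with compact support in $\{\rho>0\}$. Minimize $\int\e^{2\lambda}(|\nabla f|^2+2Ff)$ over axisymmetric functions that vanish for $|x|\ge R$. The minimizers are regular solutions in $\{|x|<R\}$. For fixed $\kappa$, their energies and local norms are bounded as $R\to\infty$, by the Sobolev inequality outside a small neighborhood of the rods. Outside a large fixed ball they are bounded by a multiple of $\e^{-2\lambda}-1$, which is positive, of order $|x|^{-1}$, and annihilated by $\Lop$. A limit is a regular solution of $\Lop f=F$ with $f=O(|x|^{-1})$. Regular functions have $|\nabla^2f|=O(\dd^{-1})$ locally, so $f\in\X$.

\emph{Step 2: the uniform estimate for regular $f\in\X$.} Suppose that $\kappa\to0$, $\|f\|_\X=1$ and $\|\Lop f\|_\Y\to0$. Lemma \ref{lem:flat} gives $\|\nabla\lambda\cdot\nabla f\|_\Y\gtrsim1$. Outside the balls $\{|x-z_j|<R_0m_j\}$ we have $\varpi\lesssim R_0^{-1}$. By \eqref{drift} and \eqref{products}, we can fix a large $R_0$ and, along a subsequence, an index $j$ such that
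\begin{equation}\label{conc}
\langle z_j\rangle^{31/20}\|\nabla\lambda\cdot\nabla f\|_{L^p(|x-z_j|<R_0m_j)}\gtrsim1 .
\end{equation}
Here $31/20=11/4-3/p$. Set
\[
\tilde f(x)=\langle z_j\rangle^{31/20}m_j^{-4/5}\bigl(f(z_j+m_jx)-f(z_j)\bigr).
\]
On $\{|x|<1/m_j\}$, the $C^{4/5}$ seminorm of $\tilde f$ is bounded. Let $\Lop_0$ be the operator $\Lop$ for the single rod $[-1,1]$. The other rods contribute $O(\kappa)$, so $\Lop_0\tilde f\to0$ in $L^p_{\rm loc}$. A subsequence converges locally uniformly to a regular solution of $\Lop_0f_\infty=0$ with $|f_\infty|\lesssim|x|^{4/5}$.

Use the spheroidal coordinates $\rho=\sqrt{\xi^2-1}\,\sin\vartheta$, $z=\xi\cos\vartheta$. For the unit rod, $\e^{2\lambda}=(\xi-1)/(\xi+1)$. The coefficient $f_l(\xi)$ of the $l$-th Legendre polynomial in $f_\infty$ therefore solves
\[
\bigl((\xi-1)^2f_l'\bigr)'=l(l+1)\,\frac{\xi-1}{\xi+1}\,f_l,\qquad\xi>1 .
\]
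Since $f_l$ is bounded near $\xi=1$, we have $(\xi-1)^2f_l'\to0$ there. So $f_0$ is constant. For every $l$, the function $(\xi-1)^2f_lf_l'$ is nondecreasing and starts at zero, so $f_l^2$ is nondecreasing. Infinity is a regular singular point, with solutions behaving like $\xi^l$ and $\xi^{-l-1}$. For $l\ge1$ the growth bound excludes the first behavior. Thus $f_l\to0$ at infinity, and $f_l\equiv0$. Hence $f_\infty$ is constant, and it is zero because $f_\infty(0)=0$.

We now apply \eqref{CZ} to $\tilde f$ in the charts described at the start of the proof. At an endpoint, the Hessians in $\R^3$ and $\R^6$ satisfy $|\nabla_x^2\tilde f|\lesssim|y|^{-2}|\nabla_y^2\tilde f|$. Indeed, $\p_1\tilde f/y_1$ and $\p_2\tilde f/y_2$ are eigenvalues of $\nabla_y^2\tilde f$, and their sum is $4|y|^2\tilde f_\rho/\rho$. Moreover, $|y|^{-2p}dx$ is a multiple of Lebesgue measure on $\R^6$ times the last weight in \eqref{weights}. We conclude that $\tilde f\to0$ in $W^{2,p}_{\rm loc}(\R^3)$. By \eqref{drift} and Hardy's inequality, this contradicts \eqref{conc}.

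\emph{Step 3: general data.} Approximate $F\in\Y$ in $L^p_{\rm loc}$ by data as in Step 1 whose $\Y$ norms are at most $C\|F\|_\Y$. By Step 2, a weak limit of the solutions solves $\Lop f=F$ and satisfies $\|f\|_\X\lesssim\|F\|_\Y$.
\end{proof}

\section{Solving the gluing system}

\begin{prop}\label{prop:solve}
For small $\kappa$, the system \eqref{sys} has a solution $(s,b,a,c,\phi)\in\X^4\times\Z$, with multipliers $\beta$ and $\alpha_j$, that depends continuously on $(T,\delta)$ and satisfies
\begin{equation}\label{size}
\|s\|_\X+\|b\|_\X+\|a\|_\X+\|c\|_\X+\|\phi\|_\Z\preceq\kappa .
\end{equation}
\end{prop}

\begin{proof}
Apply the solution operators of Lemmas \ref{lem:scalar}--\ref{lem:electric} to the right-hand sides of \eqref{sys}. This defines a map $\mathcal T=(\mathcal T_s,\mathcal T_b,\mathcal T_a,\mathcal T_c,\mathcal T_\phi)$. We consider it on the set where all five norms are at most $\kappa^{4/5}$.

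On this set $u$ and $w$ are bounded. The functions $H$, $H_w$ and $H_{ww}$ vanish to second order at $u=0$, and $\|u\|_\Z\preceq1$. Since $\dd^{-1}\in L^p_{\rm loc}$, the bound \eqref{bg1} gives
\begin{equation}\label{mult}
\|(E_0-1)f\|_{L^p}+\|(\e^{2\lambda}-1)f\|_{L^p}\lesssim\kappa\bigl(\|f\|_{L^p}+\|f\|_{L^\infty}\bigr).
\end{equation}
Hence each term of \eqref{syss}--\eqref{sysc} that has an explicit factor $\kappa$ is $O^*(\kappa)$ in $\Y$, with Lipschitz constant $O^*(\kappa)$. By \eqref{products}, the remaining quadratic terms have Lipschitz constant $O(\kappa^{4/5})$, and the two linear terms $\nabla\lambda\cdot\nabla s$ and $\nabla\lambda\cdot\nabla a$ have Lipschitz constant $O(1)$.

At the origin, the right-hand side of \eqref{sysphi} is
\[
\bigl(E_0H_u(\eps^2\e^{2\lambda},U_*)-\gamma(U_*)\bigr)+\Bigl(\gamma(U_*)-\sum_j\sigma_j\gamma(U_j)\Bigr).
\]
Its weighted $L^p$ norm is $O^*(\kappa)$. For the first bracket this follows from \eqref{mult}, and the second is $O(\sum_{j\ne l}U_jU_l)$. The derivative of this right-hand side with respect to $\phi$ is the operator $EH_{uu}-\gamma'(U_*)-\nabla s\cdot\nabla$. It has norm $O^*(\kappa^{4/5})$, because $|EH_{uu}-\gamma'(U_*)|\lesssim\kappa^{4/5}+\kappa/\dd$. The derivatives with respect to $s,b,a,c$ have norm $O^*(1)$.

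Thus $\mathcal T(0)=O^*(\kappa)$. All Lipschitz constants are $O^*(\kappa^{4/5})$, except for those of $\mathcal T_a$ in $s$, of $\mathcal T_c$ in $a$, and of $\mathcal T_\phi$ in $(s,b,a,c)$, which are $O^*(1)$. These exceptions have a triangular form, so we use the norm
\[
\|s\|_\X+\|b\|_\X+\kappa^{1/30}\|a\|_\X+\kappa^{2/30}\|c\|_\X+\kappa^{3/30}\|\phi\|_\Z .
\]
Its ball of radius $\kappa^{9/10}$ lies in the set above, and there $\mathcal T$ has Lipschitz constant $O^*(\kappa^{1/30})$. So $\mathcal T$ has a unique fixed point in this ball. Let $\Xi$ be the left-hand side of \eqref{size}. Estimating $s,b,a,c,\phi$ in this order gives $\Xi\preceq\kappa+\kappa^{4/5}\Xi$, which proves \eqref{size}.

For continuity, fix $\kappa$. As the contraction is uniform, it suffices to show that $\mathcal T$ is continuous in $(T,\delta)$ at each fixed argument. The coefficients $\chi$ and $\e^{2\lambda}$ are bounded and vary continuously almost everywhere, and $E_0$ varies continuously in $L^p_{\rm loc}$. For fixed $f\in\X$, the function $f_z/r_j^\pm$ varies continuously in $L^p_{\rm loc}$, by Hardy's inequality and smooth approximation. The terms that depend on the parameters have uniformly small tails in the relevant norms. Hence the right-hand sides are continuous and the linear operators are strongly continuous. Their inverses are uniformly bounded, and so are strongly continuous too.
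\end{proof}

The forces are determined by the first-order terms of the solution. Put
\[
\hat a=-\Gamma_3*(\nabla\lambda\cdot\nabla S_*).
\]

\begin{prop}\label{prop:exp}
The solution of Proposition \ref{prop:solve} satisfies
\begin{gather}
\|s-\kappa S_*\|_\X+\|a-\kappa A_*-\kappa\hat a\|_\X\preceq\kappa^2,\label{exp1}\\
\|a-\kappa A_*\|_\X+\|b-\kappa B_*\|_\X+\|c-\kappa S_*\|_\X\preceq\kappa^{6/5}.\label{exp2}
\end{gather}
\end{prop}

\begin{proof}
By \eqref{size}, the terms of \eqref{syss}--\eqref{sysc} that are quadratic in $\nabla s,\nabla a,\nabla b$ are $O^*(\kappa^2)$ in $\Y$. By \eqref{size} and \eqref{mult}, we make an error of the same size if we replace $(E,w,u)$ by $(1,\eps^2,U_*)$ in the terms with a factor $\kappa$. These terms are even in $u$, so with the same error we may write them as sums over the individual spikes. By \eqref{Hvalues} and \eqref{S}, the following equations then hold up to $O^*(\kappa^2)$ in $\Y$:
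\begin{gather*}
\Delta_4s=\kappa\Delta_4S_*,\qquad \Delta a=\kappa\Delta A_*-\nabla\lambda\cdot\nabla s,\\
\Lop b=\kappa\Lop B_*-2\kappa\nabla\lambda\cdot\nabla B_*,\qquad \Delta_2c+\beta\eta=\kappa\Delta_2S_*-2\nabla\lambda\cdot\nabla a .
\end{gather*}
The first line, Lemma \ref{lem:flat} and \eqref{products} give \eqref{exp1}. By \eqref{smalldrift} we have $\|\hat a\|_\X\preceq\kappa^{1/5}$, which gives the bound for $a$ in \eqref{exp2}. By \eqref{products} and \eqref{smalldrift}, the last terms of the two equations in the second line are then $O^*(\kappa^{6/5})$. Since $\Delta_2S_*$ has integral zero over the half-plane, Lemmas \ref{lem:flat} and \ref{lem:electric} complete the proof.
\end{proof}

\section{Proof of the main result}

Two families of numbers measure the failure of equilibrium. They are
\[
\mathcal S_j=\int\bigl(\Delta u+\nabla s\cdot\nabla u-EH_u\bigr)Z_j,\qquad
\mathcal H_j=\bigl[2\lambda^{(j)}+2a-s\bigr]_j .
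\]
By \eqref{sysphi}, $\mathcal S_j=\sum_l\alpha_l\int Z_lZ_j$. This Gram matrix is invertible, so all $\alpha_j$ vanish if all $\mathcal S_j$ do. We shall see that $\mathcal H_j$ measures the jump of the conical defect across the $j$-th horizon. Put
\[
M_j=M+\mu_j,\qquad g_{jl}=\frac{\sgn(j-l)}{(j-l)^2}\ \ (j\ne l),\qquad g_{jj}=0,\qquad T_0=T_n=0 .
\]

\begin{lemma}\label{lem:spike}
Uniformly in $(T,\delta)$, as $\kappa\to0$,
\[
\frac{L^2}{8\pi\kappa}\,\mathcal S_j\longrightarrow \mathcal S_j^0:=T_j-T_{j-1}+\sum_l(MM_l-\eps^2N^2)g_{jl}-\frac{\varrho(0)}3\mu_j\delta_j .
\]
\end{lemma}

\begin{proof}
We first treat $\int(\Delta u-\gamma(u))Z_j$. Since $\Delta Z_j=\gamma'(U_j)Z_j$, the terms that contain $\phi$ contribute
\[
\int\bigl(\gamma'(U_j)-\gamma'(U_*)\bigr)Z_j\phi+O(\|\phi\|_{L^\infty}^2)=O^*(\kappa^2).
\]
Let $\gamma_1(t)=t-\gamma(t)$, which is odd and $O(t^3)$. What remains is $\int\bigl(\gamma_1(U_*)-\sum_l\sigma_l\gamma_1(U_l)\bigr)Z_j$. For bounded $t$ and $t'$,
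\[
|\gamma_1(t+t')-\gamma_1(t)-\gamma_1(t')-\gamma_1'(t)t'|\lesssim|t|\,t'^2 .
\]
We use this with $t=\sigma_jU_j$ and $t'=U_*-t$. The integrals of $U_j^2U_l^2$ and of $U_jU_lU_{l'}$, with distinct indices, are $O^*(\kappa^2)$. For the triple product, the reason is that two of the three centers are at distance at least $2L-C$. After an integration by parts we get
\[
\int(\Delta u-\gamma(u))Z_j=-\sum_{l\ne j}\sigma_j\sigma_l\int\gamma_1(U_j)\,\p_zU_l+O^*(\kappa^2).
\]
The formula $U=(4\pi r)^{-1}\e^{-r}*\gamma_1(U)$ shows that $\int\gamma_1(U)\e^{\pm z}=4\pi\Lambda$. Let $\ell=|\tau_j-\tau_l|$. By Lemma \ref{lem:U} and dominated convergence,
\[
-\int\gamma_1(U_j)\,\p_zU_l=4\pi\Lambda^2\sgn(j-l)\,\ell^{-1}\e^{-\ell}(1+o(1)).
\]
Neighbors have opposite signs, so \eqref{L} and \eqref{param} yield
\begin{equation}\label{repulsion}
\int(\Delta u-\gamma(u))Z_j=8\pi\kappa L^{-2}\bigl(T_j-T_{j-1}+o(1)\bigr).
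\end{equation}

The rest of $\mathcal S_j$ is $\int\bigl(\nabla s\cdot\nabla u+\gamma(u)-EH_u\bigr)Z_j$. Put $\bar v=\bar\lambda+\kappa A_*$. By \eqref{bg2} and \eqref{exp2}, the relations
\[
E-1=2(\kappa S_*-\bar v),\qquad w-\eps^2=2\eps^2(\bar v+\kappa B_*)
\]
hold up to errors $O^*(\kappa^{6/5}+\kappa^2\dd^{-2})$. Terms that are quadratic in $E-1$ and $w-\eps^2$ obey the same bound, and $\dd^{-2}$ is locally integrable. In the linear terms, replacing $u$ by $\sigma_jU_j$ changes the integral by $O^*(\kappa^2)$. By \eqref{Hvalues} and \eqref{densities}, the integral equals
\[
\kappa\int\bigl(\nabla S_*\cdot\nabla U_j-2S_*\gamma(U_j)\bigr)\p_zU_j-2\int\bar v\,\p_z\varrho_j+2\kappa\eps^2\int B_*\,\p_z\varsigma_j+O^*(\kappa^{6/5}).
\]
The contributions of $S_j$, $A_j$ and $B_j$ vanish by parity about $\tau_j$. Those of $S_l$ with $l\ne j$ are $O^*(\kappa^2)$. For $l\ne j$, integration by parts and Lemma \ref{lem:U} give
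\[
-2\int A_l\,\p_z\varrho_j+2\eps^2\int B_l\,\p_z\varsigma_j=8\pi L^{-2}\bigl((M^2-\eps^2N^2)g_{jl}+o(1)\bigr).
\]
Finally, $\int|x-e|^{-1}\p_z\varrho_j=-4\pi\,\p_zA_j(e)$ for every point $e$. Hence
\[
-2\int\bar\lambda\,\p_z\varrho_j=-4\pi\sum_{l}\sum_\pm m_l\,\p_zA_j(z_l^\pm)
=\frac{8\pi\kappa}{L^2}\Bigl(\sum_lM\mu_lg_{jl}-\frac{\varrho(0)}3\mu_j\delta_j+o(1)\Bigr).
\]
Adding these contributions to \eqref{repulsion} proves the lemma.
\end{proof}

\begin{lemma}\label{lem:hole}
Uniformly in $(T,\delta)$, as $\kappa\to0$,
\[
\frac{L^2}{4\kappa^2\mu_j}\,\mathcal H_j\longrightarrow \mathcal H_j^0:=\frac{\varrho(0)}3\delta_j+\sum_lM_lg_{jl}.
\]
\end{lemma}

\begin{proof}
Every $f\in\X$ satisfies $|[f]_j|\lesssim\kappa^{4/5}\|f\|_\X$. So \eqref{exp1} gives
\begin{equation}\label{H1}
\mathcal H_j=2[\lambda^{(j)}+\kappa A_*]_j+\kappa[2\hat a-S_*]_j+O^*(\kappa^{14/5}).
\end{equation}
As a distribution on $\R^3$, $\Delta\lambda$ is $2\pi$ times the length measure on the rods. Convolving the identity $2\nabla\lambda\cdot\nabla S_*=\Delta(\lambda S_*)-\lambda\Delta S_*-S_*\Delta\lambda$ with $\Gamma_3$, we find
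\[
\hat a(x)=\frac12\Gamma_3*(\lambda\Delta S_*)(x)+\frac14\sum_l\int_{z_l^-}^{z_l^+}\frac{S_*(x)-S_*(z')}{|x-z'|}\,dz' .
\]
Minkowski's inequality in \eqref{lambda} gives $\|\lambda\Delta S_*\|_\Y\preceq\kappa$. So the first term contributes $O^*(\kappa^{9/5})$ to $[\hat a]_j$. The terms with $l\ne j$ have gradient $O(\kappa)$ near $z_j$, and contribute $O(\kappa^2)$. At $x=z_j^\pm$, the term with $l=j$ equals $\pm\frac12m_j\p_zS_*(z_j)+O(\kappa^2)$. Therefore $[2\hat a-S_*]_j=O^*(\kappa^{9/5})$, and \eqref{H1} becomes
\[
\mathcal H_j=4m_j\,\p_z(\lambda^{(j)}+\kappa A_*)(z_j)+O^*(\kappa^{14/5}).
\]
By Lemma \ref{lem:U} and \eqref{param}, $L^2\p_zA_j(z_j)\to\varrho(0)\delta_j/3$. For $l\ne j$, we have $L^2\p_zA_l(z_j)\to Mg_{jl}$ and $\kappa^{-1}L^2\p_z\lambda_l(z_j)\to\mu_lg_{jl}$. The lemma follows.
\end{proof}

The multiplier $\beta$ and the constraint need no further parameters.

\begin{lemma}\label{lem:constraint}
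If $\alpha_1=\dots=\alpha_n=0$ and $\kappa$ is small, then $\beta=0$ and $\Q\equiv0$.
\end{lemma}

\begin{proof}
All unknowns are smooth for $\rho>0$, by elliptic regularity in two dimensions. Lemma \ref{lem:bianchi} and \eqref{sysc} give
\begin{equation}\label{dbar}
\bar\p\Q=\tfrac12\beta\eta\,\p W\qquad\text{for }\rho>0 .
\end{equation}
Inserting \eqref{ansatz} into \eqref{Q} and using \eqref{weyl}, we obtain
\begin{equation}\label{Qexp}
\e^{-s}\Q=\I\bigl(\p c-(1-\chi^2)\p s-2\chi\,\p a\bigr)+\rho\,\mathcal R,
\end{equation}
where
\[
\mathcal R=\p^2s+(\p s)^2-2\p c\,\p s+2(\p a)^2-2\e^{2v}(\p h)^2+\kappa(\p u)^2,\qquad |\mathcal R|\in\Y .
\]
For real $f$ we have $\im\p f=-f_\rho/2$, and Lemma \ref{lem:bg}(a) gives $|\im\chi|\lesssim\rho/\dd$. Hence $\rho^{-1}\re\Q\in\Y$ by \eqref{products}. As in the proof of Lemma \ref{lem:flat}, it follows that $\Q$ and $\rho^{-1}\re\Q$ are locally integrable for $d\rho\,dz$ up to the axis. Also, the planar mean of $|\Q|$ over $\{R<|\zeta|<2R,\ \rho>0\}$ is $O(R^{-7/4})$.

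Extend $\Q$ and the right-hand side of \eqref{dbar} to $\rho<0$ by the rule $f(\bar\zeta)=-\overline{f(\zeta)}$. Then \eqref{dbar} holds on the whole plane in the sense of distributions. Indeed, cut off a test function in the strip $|\rho|<t$, by a factor that is even in $\rho$. The contributions of $\im\Q$ from the two sides cancel to first order. The error is therefore bounded by the integral of $|\re\Q|/\rho+|\Q|$ over a bounded part of $\{0<\rho<t\}$, and this tends to zero with $t$.

Now test the equation with a cutoff function of radius $R$, and let $R\to\infty$. The left-hand side is $O(R^{-3/4})$, so the extended source has integral zero. This means that $\beta\int\eta W_\rho\,d\rho\,dz=0$. Since $W=\rho\e^s$, the integral is $1+o(1)$, and so $\beta=0$. Thus $\Q$ is entire. Its means over large annuli tend to zero, so it vanishes.
\end{proof}

\begin{lemma}\label{lem:reg}
If all multipliers vanish, then $s,a,b,c,u$ are regular. The function $u$ and its derivatives decay exponentially, and $|\nabla^if|=O(|x|^{-1-i})$ for $f=s,a,b,c$ and all $i\ge0$.
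\end{lemma}

\begin{proof}
Here $\kappa$ is fixed. Consider the chart \eqref{chart} at an endpoint. Let $\Delta_{d,d'}$ be the Laplacian of $\R^d\times\R^{d'}$ acting on functions of the two radii $y_1,y_2$. Put $\hat\lambda=\lambda-\log y_1$ and $\hat E=4|y|^2E$. By Lemma \ref{lem:bg}(b), the functions $\hat\lambda$, $\e^{2\lambda}$ and $\hat E\e^{2(a-c)}$ are regular. With gradients taken in $y$, the equations read
\begin{align*}
\Delta_{3,3}\e^s&=-2\kappa\e^s\hat EH,\\
\Delta_{2,2}u&=-\nabla s\cdot\nabla u+\hat EH_u,\\
\Delta_{4,2}b&=-\nabla(s+2a+2\hat\lambda)\cdot\nabla b-\kappa\hat E(1+b)H_w,\\
\Delta_{2,2}a&=-y_1^{-1}\p_1s-\nabla s\cdot\nabla(a+\hat\lambda)-\e^{2v}|\nabla h|^2+\kappa\hat E(wH_w-H),\\
\Delta_{1,1}c&=-2y_1^{-1}\p_1a-\nabla a\cdot\nabla(a+2\hat\lambda)+\e^{2v}|\nabla h|^2-\tfrac\kappa2|\nabla u|^2-\kappa\hat EH .
\end{align*}
All unknowns are H\"older continuous. Their $y$-gradients lie in $L^{15}_{\rm loc}$ in the spaces of dimension four and six that occur here. This follows from $|\nabla_yf|=2|y||\nabla_xf|$, since $dx$ is a multiple of $|y|^2y_1y_2\,dy_1\,dy_2$. The first four equations hold weakly across $\{y_1y_2=0\}$, which has codimension at least two. The last one holds across this set away from the origin, because $c$ was constructed as a potential on the whole plane. The origin is removable once the right-hand side is bounded.

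Fix a small $\nu\in(0,1)$. A function of the two radii is $C^{i,\nu}$ on $\R^d\times\R^{d'}$ if and only if its even extension is $C^{i,\nu}$ on $\R^2$. If such an $f$ is $C^{i+2,\nu}$, then $y_1^{-1}\p_1f=\int_0^1\p_1^2f(ty_1,y_2)\,dt$ is $C^{i,\nu}$.

The first equation gives $s\in C^{2,\nu}$. The right-hand sides of the next three then lie in $L^{15/2}_{\rm loc}$. Since $15/2>6$, the functions $u,b,a$ are $C^{1,\nu}$, and hence $C^{2,\nu}$. The last equation now gives $c\in C^{2,\nu}$. Repeating the Schauder estimates in this order proves smoothness. At the other points of the axis, the same argument applies in the coordinates $(\rho,z)$, with the operators $\Delta_2,\dots,\Delta_5$.

On unit balls far from the rods, this argument bounds all derivatives uniformly. By interpolation, $\nabla s\to0$ at infinity. Thus $\Delta u+\nabla s\cdot\nabla u=(1+o(1))u$ for large $|x|$. By comparison and interior estimates, $u$ and its derivatives are $O(\e^{-|x|/2})$. The same bootstrap on rescaled annuli now gives $|\nabla^if|=O(|x|^{-3/4-i})$ for $f=s,a,b,c$. Consequently $\Delta_4s$, $\Delta a$, $\Delta b$ and $\Delta_2c$ are $O(|x|^{-7/2})$, and $\Delta_2c$ has mean zero on the plane. The representation by potentials improves the decay to $O(|x|^{-1})$, and a second bootstrap gives the bounds on derivatives.
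\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: choice of the parameters.} We solve the $2n-1$ equations
\begin{equation}\label{finite}
\mathcal S_1=\dots=\mathcal S_n=0,\qquad \mathcal H_1=\dots=\mathcal H_{n-1}=0 .
\end{equation}
The limit map $(T,\delta)\mapsto(\mathcal S_1^0,\dots,\mathcal S_n^0,\mathcal H_1^0,\dots,\mathcal H_{n-1}^0)$ is affine, and its linear part is invertible. To see this, take an element of the kernel. It has $\delta_1=\dots=\delta_{n-1}=0$ because $\varrho(0)>0$. Summing the first $n$ equations gives $\delta_n=0$, and then $T_j-T_{j-1}=0$ gives $T=0$.

To find the zero of the limit map, note that
\[
\mathcal S_j^0+\mu_j\mathcal H_j^0=T_j-T_{j-1}+\sum_l(M_jM_l-\eps^2N^2)g_{jl},
\]
and that the summand is antisymmetric in $(j,l)$. Hence all $\mathcal S_j^0$ and $\mathcal H_j^0$ vanish at $(T^*,\delta^*)$, where $T^*$ is given by \eqref{Tstar} and
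\[
\delta_j^*=-\frac3{\varrho(0)}\sum_lM_lg_{jl}.
\]
By \eqref{signs}, every $T_j^*$ is positive. This is where the alternation of the signs is needed. With equal signs, $T$ would enter \eqref{repulsion} with the opposite sign, and the limit system would have no admissible zero.

Let the parameter set be a small closed ball about $(T^*,\delta^*)$. The normalized left-hand sides of \eqref{finite} are continuous by Proposition \ref{prop:solve}. They converge uniformly to the limit map by Lemmas \ref{lem:spike} and \ref{lem:hole}. Brouwer's theorem therefore gives a solution of \eqref{finite} for every small $\kappa$, and this solution tends to $(T^*,\delta^*)$.

For these parameters all $\alpha_j$ vanish. By Lemma \ref{lem:constraint}, the equations \eqref{red} and the constraint $\Q=0$ hold. So \eqref{metric}, \eqref{harrison} and \eqref{ansatz} define a solution of \eqref{EMKG} for $\rho>0$, and Lemma \ref{lem:reg} applies to it.

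\emph{Step 2: absence of struts.} We evaluate \eqref{Qexp} on the axis, using Lemma \ref{lem:bg}(a). It shows that $c-s$ is constant on each component of the axis minus the rods, and that $c-2a$ is constant on each rod.

Thus $K-s=k+c-s$ is constant on each of the $n+1$ components. It is zero on the two unbounded ones, by decay. By Lemma \ref{lem:bg}(d), its jump across the $j$-th rod is
\[
2[\lambda^{(j)}]_j+[c-s]_j=[2\lambda^{(j)}+2a-s]_j=\mathcal H_j .
\]
By \eqref{finite}, it follows that $K=s$ on the whole axis outside the rods. This is the condition for \eqref{metric} to have no conical singularity there.

On the $j$-th rod we have $w=0$. So the number
\begin{equation}\label{grav}
\mathfrak g_j=\lim_{\rho\to0}\frac{V^2\e^{-K}}{\rho}=(1-\eps^2)^2\,\e^{2a-c}\lim_{\rho\to0}\frac{\e^{2\lambda-k}}{\rho}
\end{equation}
is a positive constant, again by Lemma \ref{lem:bg}(d).

\emph{Step 3: smoothness and asymptotic flatness.} By Lemmas \ref{lem:bg}(b) and \ref{lem:reg}, in an endpoint chart
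\[
g=-y_1^2f_1\,dt^2+y_2^2f_2\,d\theta^2+f_3\,(dy_1^2+dy_2^2),\qquad \mathcal A=y_1^2f_4\,dt .
\]
Here $f_1,f_2,f_3$ are positive. All $f_i$ are regular, and hence are smooth functions of $(y_1^2,y_2^2)$ by Whitney's theorem on even functions \cite{Wh}. By Step 2, $f_3=f_2$ on $\{y_2=0\}$ and $f_3=\mathfrak g_j^{-2}f_1$ on $\{y_1=0\}$. Put $Y_\pm=y_1\e^{\pm\mathfrak g_jt}$ and $\xi_1+\I\xi_2=y_2\e^{\I\theta}$. Then
\[
g=\frac{f_1}{\mathfrak g_j^2}\,dY_+dY_-+f_2\,(d\xi_1^2+d\xi_2^2)
+\frac{f_3-\mathfrak g_j^{-2}f_1}{4y_1^2}\,\bigl(d(y_1^2)\bigr)^2+\frac{f_3-f_2}{4y_2^2}\,\bigl(d(y_2^2)\bigr)^2,
\]
and $y_1^2\,dt=(Y_-dY_+-Y_+dY_-)/(2\mathfrak g_j)$. Since $y_1^2=Y_+Y_-$ and $y_2^2=\xi_1^2+\xi_2^2$, the fields $g,\mathcal A,u$ are smooth on the axis. They also extend smoothly across the bifurcate Killing horizon $\{Y_+Y_-=0\}$. At the other points of $\{\rho=0\}$, only one of the two substitutions is needed, with $\rho$ in place of $y_1$ or $y_2$.

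The circles of rotation over a rod have positive length in its interior and shrink to points at its two ends. So each rod gives a boundary sphere of $\Sigma$. This proves properties (i) and (ii).

Far from the rods, in the Cartesian coordinates of $\R^3$,
\[
\hat g=V^{-2}\Bigl(\e^{2K}|dx|^2+\frac{\e^{2s}-\e^{2K}}{\rho^2}\,(x_1dx_2-x_2dx_1)^2\Bigr).
\]
The function $\e^{2s}-\e^{2K}$ is smooth and even in $\rho$, and it vanishes on the axis. So property (iii) follows from Lemma \ref{lem:reg} and \eqref{harrison}, with $\Psi(\infty)=\eps$. If $\omega=0$, then $h\equiv0$ and hence $\Psi\equiv0$.

\emph{Step 4: asymptotics.} The formula for $\mathfrak g_j$ in \eqref{area} follows from \eqref{grav}, \eqref{size} and Lemma \ref{lem:bg}(d). The area of the $j$-th horizon is
\[
2\pi\int_{z_j^-}^{z_j^+}\lim_{\rho\to0}\frac{W\e^K}{V^2}\,dz=\frac{2\pi}{\mathfrak g_j}\int_{z_j^-}^{z_j^+}\e^s\,dz=\frac{4\pi m_j}{\mathfrak g_j}(1+o(1)),
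\]
which gives the rest of \eqref{area}. The expansion \eqref{uexp} follows from \eqref{size}, since $z_j-\tau_j=O(L^{-2})$. Finally, $z_{j+1}-z_j=L-\log T_j^*+o(1)$ by Step 1, and solving \eqref{L} for $L$ gives \eqref{spacing}.
\end{proof}

\end{document}
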